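\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Polishability of analytic subgroups of Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an analytic subgroup of a Polish group. We show that $H$ is Polishable if and only if its coset equivalence relation does not reduce $E_1$, if and only if each $\sigma$-compact subset of $H$ lies in a Polishable subgroup of $H$. In particular, the coset relation of every analytic non-Borel subgroup reduces $E_1$. Solecki proved the first equivalence for analytic ideals and for abelian Borel subgroups. Our proof uses a new Ramsey-type dichotomy for arbitrary analytic equivalence relations containing $E_1$.
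\end{abstract}

\maketitle

\section{Introduction}

This article answers a question about an analytic subgroup $H$ of a Polish group $G$. What can prevent $H$ from being \textit{Polishable}, that is, from carrying a Polish group topology which makes the inclusion into $G$ continuous?

Both outcomes occur among familiar groups, often side by side:
\begin{itemize}
\item in $\mathbb{R}^\omega$, the subgroup $\ell^1$ is Polishable and $\ell^\infty$ is not;
\item an analytic ideal on $\omega$, viewed as a subgroup of $2^\omega$, is Polishable exactly when it is a P-ideal (\cite{solecki_ideals}); and
\item in $\Homeo_+(M)$, with $M$ the interval or the circle, $\Diff_+^{1+AC}(M)$ is Polishable and $\Diff_+^{1+BV}(M)$ is not (\cite{cohen}).
\end{itemize}

There is a natural candidate for a common cause of the negative results. Let $E_H$ be the coset relation on $G$, so that $g\,E_H\,g'$ means $g'g^{-1}\in H$, and let $E_1$ be eventual equality on $(2^\omega)^\omega$. Kechris and Louveau proved in \cite{kl} that $E_1$ is not Borel reducible to the orbit relation of any Polish group action. So it does not reduce to $E_H$ when $H$ is Polishable. They also asked whether $E_1$ is the only obstruction of its kind; see \cite{cmr} for the history of this problem.

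For coset relations, the best results we know of are due to Solecki. He showed that a non-Polishable $H$ has $E_1$ reducible to $E_H$ when $H$ is an analytic ideal (\cite{solecki_ideals}), when $H$ is Borel and abelian, and when $H$ is an increasing union of a sequence of Polishable subgroups (\cite{solecki_coset}). This leaves open both the non-abelian case and the case of general analytic subgroups, abelian or not. Our main result covers all of them.

\begin{thm}[see Theorem \ref{thm_main}] \label{thm_1}
For an analytic subgroup $H$ of a Polish group $G$, the following are equivalent.
\begin{enumerate}
\item $H$ is Polishable.
\item Every $\sigma$-compact subset of $H$ is contained in a Polishable subgroup of $H$.
\item $E_H$ is Borel reducible to the orbit relation of a Polish group action.
\item $E_1$ is not Borel reducible to $E_H$.
\item $E_1$ is not continuously reducible to $E_H$.
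\end{enumerate}
\end{thm}

Polishable subgroups are Borel, so each of (2)--(5) forces an analytic subgroup to be Borel. Condition (2) plays for groups the role of the P-property for ideals.

The passage to analytic objects is special to groups, since (3) and (4) are not equivalent for analytic equivalence relations in general. Consider the relation on linear orders of $\omega$ which identifies isomorphic well-orders and puts all other orders in a single class. It has no perfect set of inequivalent points, so it does not reduce $E_1$. It has a non-Borel class, so it reduces to no orbit relation. By Theorem \ref{thm_1}, a coset relation cannot behave in this way.

Our second result is the combinatorial basis of the first, and it does hold for all analytic relations.

\begin{thm}[see Theorem \ref{thm_cube}] \label{thm_2}
Let $E\supseteq E_1$ be an analytic equivalence relation on $(2^\omega)^\omega$. Then either $E_1$ is continuously reducible to $E$, or some $E$-class contains a product $\prod_i X_i$ of nonempty perfect sets.
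\end{thm}

The closest earlier statements are those of Kanovei, Sabok and Zapletal (\cite{ksz} Theorems 9.26 and 9.27). They canonize on such products the relations which are classifiable by countable structures or reducible to an analytic P-ideal.

One step in our proof of Theorem \ref{thm_1} resembles Cohen's proof in \cite{cohen} that $\Diff_+^{1+BV}(M)$ has no Polish group topology, which builds on his work with Kallman \cite{ck}. There the group is covered by balls for the total variation of $\log f'$. In a Polish topology, Baire category and the Pettis theorem would make one ball a neighborhood of the identity, and this is contradicted by an uncountable family whose quotients all avoid that ball. Here we call a closed set \textit{thick} when it admits no perfect separated family of this sort, and we declare the thick sets to be the neighborhoods of the identity. In the absence of $E_1$ this yields a finer Polish group around $H$. We then iterate, and prove that the iteration reaches $H$.

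The use of a transfinite sequence of Polish groups to approximate a subgroup is due to Solecki (\cite{solecki_top}; see also \cite{fs}). Our fusion constructions for $E_1$ follow \cite{kl}, and the Ramsey space of Section 3 is modeled on the theorems of Milliken \cite{milliken} and Laver \cite{laver}. Three steps appear to be new: the chain construction in Theorem \ref{thm_cube}, the cancellation which replaces commutativity in Proposition \ref{prop_kernel}, and the pressing-down argument which replaces Borel rank in Proposition \ref{prop_stable}.

Section 3 proves Theorem \ref{thm_2}. Section 4 constructs one refinement of the ambient group, and Section 5 carries out the iteration.

\section{Preliminaries and notation}

We use \cite{kechris} for descriptive set theory, including the theorems of Lusin--Souslin, Jankov--von Neumann and Pettis. We write $E\leq_c F$ when $E$ is continuously reducible to $F$.

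Fix $\nu:\omega\to\omega$ with $\nu(m)\leq m$, taking each value infinitely often. For $p,q\in2^\omega$, put $p\sim q$ if $\nu$ is bounded on $\{m:p(m)\neq q(m)\}$. This is a homeomorphic copy of $E_1$. We call $m$ a \textit{record} for $(p,q)$ if $p(m)\neq q(m)$, and $\nu(m')<\nu(m)$ for every $m'<m$ with $p(m')\neq q(m')$. Thus $p\not\sim q$ exactly when there are infinitely many records.

A \textit{cube} is a product $Q=\prod_{i\in I}Q_i$ of nonempty perfect subsets of $2^\omega$, where $I$ is countable and possibly finite or empty. We call the elements of $I$ its \textit{variables}. A \textit{subcube} is obtained by shrinking each $Q_i$ to a nonempty perfect subset, and a \textit{portion} is a basic clopen subcube. Every dense $G_\delta$ subset of a cube contains a subcube, by the usual fusion. Hence a Baire measurable map from a cube to a Polish space is continuous on some subcube (compare \cite{ksz} Proposition 9.31).

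Finally, $P$ denotes the Baire space $\omega^\omega$, and $[s]$ is the set of extensions of $s\in\omega^{<\omega}$.

\section{Perfect products inside a single class}

We need a form of the left-variable Hales--Jewett theorem (\cite{cs}, \cite{hm}), and we include the standard ultrafilter proof. A \textit{left-variable word} over an alphabet $L$ is a word over $L\cup\{v\}$ which begins with the variable $v$. We write $w(a)$ for the result of substituting $a\in L$ for $v$ in $w$.

\begin{lemma} \label{lemma_hj}
Let the nonempty words over a countable alphabet $L$ be finitely colored. Then there are a word $u$ and left-variable words $w_0,w_1,\ldots$ such that all the words
\[ u\,w_0(a_0)\cdots w_{j-1}(a_{j-1}),\qquad j\geq0,\quad a_l\in L_l, \]
have the same color. Here $L_0,L_1,\ldots$ are arbitrary nonempty finite subsets of $L$, and $L_{j+1}$ may be chosen after $u,w_0,\ldots,w_{j-1}$.
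\end{lemma}

\begin{proof}
Let $W$ and $V$ be the semigroups of words and of left-variable words. Choose a minimal idempotent $\cW\in\beta W$ and an idempotent $\cU$ in the compact semigroup $\beta V\cdot\cW$. Each $\cU(a)$ is an idempotent of the minimal left ideal $\beta W\cdot\cW$, and so is a right identity for that ideal.

Let $C\in\cW$ be a color class. For finite $F\subseteq L$ put
\[ C_F=\{y\in C: y^{-1}C\in\cU(b)\text{ for all }b\in F\}. \]
Since $\cW\,\cU(b)=\cW$, we have $C_F\in\cW$. Since $\cU(a)\,\cU(b)=\cU(a)$, we have $y^{-1}C_{F'}\in\cU(a)$ whenever $y\in C_F$, $a\in F$ and $F'$ is finite. So we may choose $u\in C_{L_0}$, and then each $w_j$ so that all the words $u\,w_0(a_0)\cdots w_j(a_j)$ lie in $C_{L_{j+1}}$.
\end{proof}

A \textit{grid} $S$ consists of \textit{times} $0<t_0<t_1<\cdots$ and pruned trees $S_i\subseteq2^{<\omega}$, $i\in\omega$, with the following properties, where $t_{-1}=0$:
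\begin{itemize}
\item a node of $S_i$ of length $t_k$ has both immediate successors if $i<t_{k-1}$, and only the successor $0$ otherwise;
\item every other node has exactly one immediate successor.
\end{itemize}
A point $x$ of $[S]=\prod_i[S_i]$ is determined by its bits $x_i(t_k)$ with $i<t_{k-1}$, and these bits are arbitrary.

\textit{Step $k$} of $S$ is the time $t_k$ together with the sets $S_i\cap2^{t_k}$, $i<t_k$. The \textit{approximation} $r_k(S)$ is the sequence of steps $0,\ldots,k-1$. Identified with their sequences of steps, grids form a closed subset of a power of a countable discrete space.

We write $A\leq B$ if every time of $A$ is a time of $B$ and $A_i\subseteq B_i$ for all $i$. Let $[a,B]$ be the set of grids $A\leq B$ having the approximation $a$, and let $[n,B]=[r_n(B),B]$. If $[a,B]\neq\emptyset$, the \textit{depth} of $a$ in $B$ is the $n$ such that $a$ and $r_n(B)$ end at the same time. The empty approximation has depth $0$.

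\begin{lemma} \label{lemma_ramsey}
Let $\mathcal{X}$ be a set of grids in the $\sigma$-algebra generated by the analytic sets, and let $a$ have depth $n$ in $B$. Then there is $A\in[n,B]$ such that $[a,A]$ is contained in $\mathcal{X}$ or disjoint from $\mathcal{X}$.
\end{lemma}

\begin{proof}
This follows from the abstract Ellentuck theorem (\cite{todorcevic} Theorem 5.4) and axiom A.3, once we check the axioms A.1--A.4 of \cite{todorcevic} Section 5.1.

Put $a\leq_{\rm fin}b$ if both are empty, or if they end at the same time and all times and nodes of $a$ belong to $b$. Then A.1 and A.2 are immediate. For the other two axioms, let $t$ be the last time of $a$, with $t=0$ if $a$ is empty.

\smallskip\noindent\textit{Amalgamation (A.3).} If $A\in[n,B]$, we can continue $a$ using all later times and nodes of $A$, so $[a,A]\neq\emptyset$. Next suppose that $A\leq B$ and $[a,A]\neq\emptyset$. We need $A'\in[n,B]$ with $[a,A']\subseteq[a,A]$. If $a$ is empty, take $A'=A$. Otherwise keep the times and nodes of $B$ up to and including time $t$, and use the times of $A$ afterwards. Above a node of length $t+1$ which lies in $A_i$, follow $A_i$. Above any other node of that length, follow $B_i$, taking the bit $0$ at the discarded times.

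\smallskip\noindent\textit{Pigeonhole (A.4).} Let the one-step extensions of $a$ be colored with two colors. We need $A\in[n,B]$ in which they all have the same color. Let $t_0<t_1<\cdots$ be the times of $B$.

For $i<t$, the approximation $a$ prescribes finitely many nodes of $B_i$ of length $t+1$. Call the part of $B_i$ above each of them a \textit{track}. For $i\geq t$, regard all of $B_i$ as one track. A one-step extension of $a$ in $B$ is a time $t_k$, $k\geq n$, together with one node of length $t_k$ on each track with $i<t_k$.

Let $L$ be the set of finitely supported functions from tracks to $\{0,1\}$. A word of length $k-n$ over $L$ specifies such an extension: read its letters as the bits at times $t_n,\ldots,t_{k-1}$, ignoring those bits which $B$ forces to be $0$. This colors the words.

Apply Lemma \ref{lemma_hj}, and put $k_j=n+|u\,w_0\cdots w_{j-1}|$. Take $L_0$ to be the letters supported on tracks with $i<t$, and $L_{j+1}$ the letters supported on tracks with $i<t_{k_j}$. On each track, the monochromatic words describe a subtree which splits at time $t_{k_j}$ precisely when $i$ is less than the preceding time in the list $t,t_{k_0},t_{k_1},\ldots$. Otherwise it takes the bit $0$ at $t_{k_j}$.

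Let $A$ consist of $r_n(B)$ followed by the times $t_{k_j}$ and these subtrees. Continue the nodes of $B$ which lie on no track as in the previous paragraph on amalgamation. Letters can be chosen independently on different tracks, so every one-step extension of $a$ in $A$ comes from a monochromatic word.
\end{proof}

\begin{cor} \label{cor_predict}
Let $\delta_0,\delta_1,\ldots$ be finite-valued functions on grids, measurable for the $\sigma$-algebra generated by the analytic sets. Then there is a grid $S^*$ such that, for $S\leq S^*$, each $\delta_k(S)$ depends only on $r_k(S)$.
\end{cor}

\begin{proof}
Given $B_n$, finitely many applications of Lemma \ref{lemma_ramsey} produce $B_{n+1}\in[n,B_n]$ such that $\delta_k$ is constant on $[a,B_{n+1}]$ whenever $a$ has $k$ steps and depth $n$. Let $S^*$ be the limit of the $B_n$.
\end{proof}

\begin{thm} \label{thm_cube}
Let $E\supseteq E_1$ be an analytic equivalence relation on $(2^\omega)^\omega$ with $E_1\not\leq_c E$. Then some $E$-class contains a subcube of $(2^\omega)^\omega$.
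\end{thm}

\begin{proof}
The hypothesis will give us one $E$-related pair in each grid. We join such pairs end to end, in chains of three, so that one end stays fixed while the other ranges over a cube.

\smallskip\noindent\textit{Selecting a pair.} For a grid $S$, define the \textit{strips of level $j$} to be the intervals of coordinates
\[ I_j^0=[t_{5j},t_{5j+1}),\qquad I_j^1=[t_{5j+1},t_{5j+2}). \]
For $p\in2^\omega$ let $\psi_S(p)\in[S]$ have the bit $p(m)$ at time $t_{5m+3}$ on $I^0_{\nu(m)}$, and the bit $1-p(m)$ at time $t_{5m+4}$ on $I^1_{\nu(m)}$. All its other bits at times of $S$ are $0$.

The map $\psi_S$ continuously reduces $\sim$ to $E_1$, and it does not reduce $\sim$ to $E$. Hence there are $p_S\not\sim q_S$ with $\psi_S(p_S)\,E\,\psi_S(q_S)$. By the Jankov--von Neumann theorem we may choose them measurably in $S$.

If $m$ is a record for $(p_S,q_S)$, call $j=\nu(m)$ a \textit{record level}, with \textit{sign} $e=1-p_S(m)$ and \textit{opening step} $5m+3+e$. There are infinitely many record levels, and:
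\begin{enumerate}
\item[($*$)] At the opening step, $\psi_S(p_S)$ and $\psi_S(q_S)$ have bits $1$ and $0$ respectively on $I_j^e$, and both have $0$ elsewhere. At each earlier step their bits can differ only in coordinates below $I_j^e$.
\end{enumerate}

Let $\delta_{5j}(S)$ say whether $j$ is a record level and, if so, give its sign. Let $\delta_{5m+3}(S)=\delta_{5m+4}(S)=(p_S(m),q_S(m))$, and let the other $\delta_k$ be constant. Fix $S^*$ as in Corollary \ref{cor_predict}, and call its times \textit{moments}.

\smallskip\noindent\textit{Links.} We build points of $[S^*]$ by choosing their bits at successive moments. Any bit we do not mention is $0$. A \textit{link} is a pair $(z,z')$ of points under construction, together with certain moments $t_0<t_1<\cdots$ at which it \textit{makes a step}. A coordinate $i$ is \textit{open} for the link once $z_i$ and $z_i'$ have received different bits. Links obey two rules.
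\begin{enumerate}
\item[(R1)] At a moment when the link makes no step, $z_i$ and $z_i'$ receive the same bit unless $i$ is already open.
\end{enumerate}
Because of (R1), the link determines a grid $S\leq S^*$ with times $t_k$ whose trees follow $z$ and $z'$ between steps. Nodes on neither path are continued by $0$ at the other moments. After $k$ steps we know $r_k(S)$, and therefore $\delta_0(S),\ldots,\delta_k(S)$. So we know the bits which $\psi_S(p_S)$ and $\psi_S(q_S)$ have at the next step, whenever it is made. We call these the \textit{prescribed} bits.
\begin{enumerate}
\item[(R2)] At each step, $z$ and $z'$ receive the prescribed bits.
\end{enumerate}
If a link makes infinitely many steps, then $(z,z')=(\psi_S(p_S),\psi_S(q_S))$, and so $z\,E\,z'$.

A link is \textit{ready} if its next step is step $5j$ for a record level $j$. It is \textit{armed at $c$} if its last step was step $5j+e$, made at moment $c$, where $j$ is a record level of sign $e$. In that case $I_j^e$ begins at $c$.

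\smallskip\noindent\textit{Chains.} A \textit{chain} consists of points $z^0,z^1,z^2,z^3$ and links $1,2,3$, where link $l$ has the pair $(z^{l-1},z^l)$. To \textit{write $(\alpha,\beta)$ through link $l$} in a coordinate is to give the bit $\alpha$ to $z^0,\ldots,z^{l-1}$ and the bit $\beta$ to $z^l,\ldots,z^3$.

At each stage we have finitely many chains. We will choose moments $c_0<c_1<\cdots$, and assign to each $i\geq c_0$ a \textit{host} $\kappa(i)\in\{1,2,3\}$. From the time of this assignment on, $i$ is open for link $\kappa(i)$ in every chain.

A \textit{private step} of link $l$ in one chain is made as follows, at a new moment. In that chain, write the prescribed bits through $l$. In every other chain, write the same bits in each coordinate $i\geq c_0$: through $\kappa(i)$ if the two bits differ, and through any link if they agree. This is \textit{legal} if every $i\geq c_0$ at which the prescribed bits differ already has a host. A legal private step respects (R1) and (R2) for all links. In each coordinate $i\geq c_0$ it gives one bit to $z^0$ in all chains, and one bit to $z^3$ in all chains.

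We begin with a single chain, and let each link make steps until it is ready. No coordinate is opened, because a first difference would belong to a record level $j$, and step $5j$ would have come before it. Link $1$ then makes one or two more steps and becomes armed at some moment $c_0$.

\smallskip\noindent\textit{Round $r\geq1$.} Let $A,B,C$ be the links numbered $r,r+1,r+2$ modulo $3$. At the start of the round, hosts have been assigned on $[c_0,c_{r-1})$. In every chain $A$ is armed at $c_{r-1}$ and $B$ is ready. The link $C$ is ready if $r=1$, and otherwise its last step was an opening step.
\begin{enumerate}
\item In each chain where the upcoming record level of $B$ has sign $1$, let $B$ make one private step. Its prescribed bits are all $0$.

\item At a new moment $c_r$, let $A$ and $B$ both make a step in all chains at once. All prescribed bits are again $0$. Now $B$ is armed at $c_r$, and the strip $I_j^e$ for which $A$ was armed is $[c_{r-1},c_r)$ in every chain.

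\item In each chain in turn, let $A$ make private steps until its next step is the opening step of that strip. By ($*$) these steps are legal. The process ends, since otherwise the link would determine a grid in which the predicted record level is never opened.

\item At a new moment, let $A$ make its opening step in all chains at once. By ($*$), this means writing $(1,0)$ through $A$ on $[c_{r-1},c_r)$ in every chain. Make $A$ the host of these coordinates.

\item If $r>1$, let $C$ make private steps in each chain in turn until it is ready. Suppose its last step was $5m+3$ or $5m+4$. Then its strips of level at most $m$ lie below $c_r$. The first difference in a level $j>m$ would make $j$ a record level, and $C$ would be ready before reaching it. So these steps are legal. The process ends because every grid has infinitely many record levels.

\item At a new moment, replace each chain by one copy for each $\epsilon\in2^{[c_0,c_r)}$. In that copy write $(\epsilon(i),0)$ through $\kappa(i)$ for $c_0\leq i<c_r$.
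\end{enumerate}
The conditions for round $r+1$ now hold.

Each sequence of choices in (6) yields a chain in which all three links make infinitely many steps, so that $z^0\,E\,z^3$. For $i\geq c_0$, the real $z^3_i$ does not depend on the choices. The real $z_i^0$ has a free bit at (6) in each round with $c_r>i$, and its bits at all other moments do not depend on the choices. So the reals $z_i^0$, $i\geq c_0$, range independently over perfect sets $X_i$. Put $X_i=2^\omega$ for $i<c_0$. Since $E\supseteq E_1$, the product $\prod_iX_i$ lies in a single $E$-class.
\end{proof}

\section{Refining the ambient group}

In this section $H$ is an uncountable analytic subgroup of a Polish group $G$, and $E_1\not\leq_cE_H$. We fix a continuous surjection $\pi:P\to H$ and a complete metric on $G$.

A \textit{family} is a continuous map $Y$ from a cube into $H$, with variables taken from a fixed uncountable set. We write $Y'\leq Y$ if
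\[ Y'(x,z)=Y(x)Z(z), \]
where $x$ ranges over a subcube of the domain of $Y$, and $Z$ is a family in new variables. This relation is transitive. A set of families is \textit{open} if it is closed downwards, and \textit{dense} if it has a member below every family.

\begin{lemma} \label{lemma_generic}
Let $D_0,D_1,\ldots$ be dense open sets of families, and let $Y$ be a family. Then there is $R\leq Y$ such that, for each $n$, the domain of $R$ is covered by portions on which $R$ restricts to a member of $D_n$.
\end{lemma}

\begin{proof}
We construct $Y=Y_0\geq Y_1\geq\cdots$ by fusion. At stage $n$ we split finitely many factors of the domain of $Y_n$ into finitely many clopen pieces, refining the earlier splittings. We arrange that every variable is eventually treated, that every piece is eventually split, and that the diameters of the pieces tend to $0$. This divides the domain into finitely many portions.

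Consider these portions in turn. Below the restriction to a given portion there is a member of $D_n$, obtained by passing to a subcube and multiplying on the right by a family in new variables. Shrink the corresponding pieces, and multiply the whole family by this right factor. Portions treated earlier remain in $D_n$.

We end with a family $Y_n(x)Z(z)$, and we may assume that $z$ includes at least one variable. Restrict $z$ to a small portion around a point $z^0$, and put $Y_{n+1}=Y_n(x)Z(z)Z(z^0)^{-1}$. By compactness, the portion can be taken so small that $Y_{n+1}$ is uniformly within $2^{-n}$ of $Y_n$.

The domains shrink to a cube $Q$ with infinitely many variables, on which $Y_n$ converges uniformly to a continuous $\Phi:Q\to G$. The function $Y_n^{-1}\Phi$ does not depend on the variables of $Y_n$. So if $x,y\in Q$ differ in only finitely many variables, then
\[ \Phi(x)\Phi(y)^{-1}=Y_n(x)Y_n(y)^{-1}\in H \]
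for large $n$. Thus the pullback of $E_H$ under $\Phi$ contains $E_1$, and it does not continuously reduce $E_1$. By Theorem \ref{thm_cube}, $\Phi$ maps some subcube into a coset $Hg$. On that subcube $R=\Phi g^{-1}$ is a family, and $R\leq Y_n$ for all $n$.
\end{proof}

Let $V\subseteq P$ be open. A family $R$ \textit{lifts to $V$} if $R=\pi\circ\theta$ for a continuous map $\theta$ into $V$. We say that $V$ is \textit{good for $Y$} if below every $Y'\leq Y$ there is a family which lifts to $V$. This property passes to all families below $Y$. By the Jankov--von Neumann theorem and Section 2, every family lifts to $P$ after restriction to a subcube. So $P$ is good for every family.

\begin{lemma} \label{lemma_lift}
If $V$ is good for $Y$, then some $R\leq Y$ has a lift $\theta$ to $V$ with the following property. For each point $x$ and each cylinder $V'\ni\theta(x)$, the set $V'$ is good for the restriction of $R$ to some portion containing $x$.
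\end{lemma}

\begin{proof}
For a cylinder $V'$, let $D_{V'}$ consist of the families for which $V'$ is good, together with the families below which nothing lifts to $V'$. This set is dense and open. Apply Lemma \ref{lemma_generic} to these sets to get $R_0\leq Y$, and choose $R\leq R_0$ with a lift $\theta$ to $V$. On a small enough portion around $x$, the family $R$ both belongs to $D_{V'}$ and lifts to $V'$. So $V'$ is good for this restriction.
\end{proof}

We call a closed set $T\subseteq G$ \textit{thick} if every Cantor set $Z\subseteq H$ contains a Cantor set $Z'$ with $Z'Z'^{-1}\subseteq T$. Thick sets contain $1$. They are closed under finite intersections and under conjugation by $H$, and they include the closed neighborhoods of $1$ in $G$.

The next proposition produces countably many thick sets. Lemma \ref{lemma_lift} lets us insert a given Cantor set only behind an uncontrolled left factor, which in a non-abelian group cannot be moved aside. We therefore use the lemma twice with the same left factor, and cancel it.

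\begin{prop} \label{prop_kernel}
There are a nonempty Polish space $\Sigma$ and a continuous map $\rho:\Sigma\to H$ such that
\[ N_O=\overline{\rho(O)\rho(O)^{-1}} \]
is thick for every nonempty open $O\subseteq\Sigma$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of $(\sigma,\sigma')\in P\times P$ such that any two cylinders $V\ni\sigma$ and $W\ni\sigma'$ are good for a common family. This set is closed. Put $\rho(\sigma,\sigma')=\pi(\sigma)^{-1}\pi(\sigma')$.

Suppose that cylinders $V$ and $W$ are both good for $Y$, and let $Z\subseteq H$ be a Cantor set, regarded as a family in one new variable. Apply Lemma \ref{lemma_lift} to $V$ and $Y$, obtaining $R$ and $\theta$. The family $R(x)z$, $z\in Z$, lies below $Y$. Apply the lemma again to $W$ and this family, obtaining
\[ R'(x,z,y)=R(x)\,z\,F(y) \]
and a lift $\theta'$. Here $z$ ranges over a Cantor set $Z'\subseteq Z$.

We claim that $(\theta(x),\theta'(x,z,y))\in\Sigma$. Let $V'$ and $W'$ be cylinders around these two points. Then $V'$ is good for $R$ on a portion around $x$, and $W'$ is good for $R'$ on a portion around $(x,z,y)$. The restriction of $R'$ to a small portion around $(x,z,y)$ lies below both of these restrictions, which proves the claim.

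The value of $\rho$ at this point is $zF(y)$. Fixing $x$ and $y$, we see that $\rho(\Sigma\cap(V\times W))$ contains a right translate of $Z'$. Taking $V=W=P$ shows that $\Sigma\neq\emptyset$. Every nonempty open $O$ contains a set $\Sigma\cap(V\times W)$ of the kind just considered, so $N_O\supseteq Z'Z'^{-1}$.
\end{proof}

The following is the usual perfect set argument for open graphs (compare \cite{feng}).

\begin{lemma} \label{lemma_open}
Let $T$ be thick, let $X$ be a nonempty Polish space, and let $f:X\to H$ be continuous. Then $f(U)f(U)^{-1}\subseteq T$ for some nonempty open $U\subseteq X$.
\end{lemma}

\begin{proof}
Otherwise every nonempty open set contains nonempty open sets $U_0,U_1$ with $f(U_0)f(U_1)^{-1}\cap T=\emptyset$. Their images are disjoint because $1\in T$. A Cantor scheme then gives a Cantor set in $H$ in which no two distinct points $z,z'$ have both $zz'^{-1}$ and $z'z^{-1}$ in $T$. This contradicts thickness.
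\end{proof}

\begin{prop} \label{prop_refine}
There is a Polish group $G'$ with $H\leq G'\leq G$, whose inclusion into $G$ is continuous, and in which $H$ is dense. In the topology which $H$ inherits from $G'$, the sets $T\cap H$ with $T$ thick form a neighborhood base at $1$.
\end{prop}

\begin{proof}
By Lemma \ref{lemma_open}, every thick set contains some $N_O$. So the filter generated by the thick sets has a countable base of symmetric sets. It is invariant under conjugation by $H$.

\smallskip\noindent\textit{Square roots.} Let $T$ be thick. Lemma \ref{lemma_open}, applied to $(a,b)\mapsto\rho(a)\rho(b)$, gives nonempty open sets $O_1,O_2$ with
\[ \rho(O_1)\,N_{O_2}\,\rho(O_1)^{-1}\subseteq T. \]
Now apply it to the thick set $N_{O_2}$ and the map $(a,b)\mapsto\rho(a)^{-1}\rho(b)$ on $O_1\times\Sigma$. We get $O_3\subseteq O_1$ and $O_4$ with
\[ \rho(O_3)^{-1}\,N_{O_4}\,\rho(O_3)\subseteq N_{O_2}. \]
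For $g,g'\in\rho(O_3)$ and $n\in N_{O_4}$ it follows that $ngg'^{-1}=g(g^{-1}ng)g'^{-1}\in T$. Hence $N_{O_4}N_{O_3}\subseteq T$. So the sets $T\cap H$ define a first countable group topology on $H$, which refines the one inherited from $G$.

\smallskip\noindent\textit{Separability.} Let $T$ be thick. Remove from $P$ every open set whose image under $\pi$ is covered by countably many sets $Th$, $h\in H$. If anything remained, Lemma \ref{lemma_open} would give a nonempty relatively open part of the remainder whose image lies in one such set, and that part would have been removed. So countably many translates of each neighborhood cover $H$. Thus the new topology is second countable, and its two-sided completion $G'$ is a Polish group.

\smallskip\noindent\textit{Injectivity.} The inclusion of $H$ extends to a continuous homomorphism $G'\to G$. Suppose that $h_n\in H$ converges in $G'$, and that $h_n\to1$ in $G$. For thick $T$ we have $h_nh_m^{-1}\in T$ for all large $n$ and $m$. Since $T$ is closed in $G$, letting $m\to\infty$ gives $h_n\in T$ for large $n$. So $h_n\to1$ in $G'$, and the homomorphism is injective.
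\end{proof}

If $T$ is thick, then $T\cap G'$ is closed in $G'$ and $H$ is dense, so $T\cap G'$ is a neighborhood of $1$ in $G'$.

\begin{prop} \label{prop_cover}
If $H$ is covered by closed subsets $A_0,A_1,\ldots$ of $G$, then some $A_k\cap G'$ has nonempty interior in $G'$.
\end{prop}

\begin{proof}
Suppose that each $A_k\cap G'$ is nowhere dense in $G'$. We will reduce $\sim$ continuously to $E_H$. Fix a complete metric on $\Sigma$ and a point $\sigma^*\in\Sigma$, and put $w(\sigma)=\rho(\sigma)\rho(\sigma^*)^{-1}$.

For $p\in2^m$ and $j\in\omega$ we choose $\sigma_j^p\in\Sigma$, depending only on $j$ and the restriction of $p$ to $\nu^{-1}(j)$. It equals $\sigma^*$ when that restriction is empty. So
\[ \Phi_m(p)=w(\sigma_0^p)\,w(\sigma_1^p)\cdots \]
is a finite product.

At stage $m$ let $j=\nu(m)$. We replace each $\sigma_j^p$ by two points $\sigma_j^{p0},\sigma_j^{p1}$ in a small neighborhood $O$ of it. If $p,q\in2^m$ agree on $\nu^{-1}[j,\infty)$, then
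\[ \Phi_{m+1}(p0)\,\Phi_{m+1}(q1)^{-1}=u_p\,\rho(\sigma_j^{p0})\rho(\sigma_j^{p1})^{-1}\,u_q^{-1}, \]
where $u_p=w(\sigma_0^p)\cdots w(\sigma_{j-1}^p)$. We require that all these elements and their inverses avoid $A_0\cup\cdots\cup A_m$. This asks that $\rho(\sigma_j^{p0})\rho(\sigma_j^{p1})^{-1}$ avoid a closed subset of $G$ whose trace on $G'$ is nowhere dense. Such a choice is possible, because $N_O$ contains a neighborhood of $1$ in $G'$.

Take the neighborhoods so small that $\sigma_j^{p|m}$ and $\Phi_m(p|m)$ converge uniformly in $p\in2^\omega$, and that each avoidance persists in the limit. Then $\Phi(p)=\lim_m\Phi_m(p|m)$ is continuous.

If $p$ and $q$ agree on $\nu^{-1}[j,\infty)$, then all factors from the $j$-th on cancel in $\Phi_m(p|m)\Phi_m(q|m)^{-1}$. The remaining factors converge in $H$, so $\Phi(p)\Phi(q)^{-1}\in H$. If $p\not\sim q$, then $\Phi(p)\Phi(q)^{-1}\notin A_0\cup\cdots\cup A_m$ for each of the infinitely many records $m$, so it is not in $H$. This contradicts $E_1\not\leq_cE_H$.
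\end{proof}

\section{Polishability in the analytic case}

We keep the assumptions of Section 4. They remain true with $G'$ in place of $G$, so we may iterate. Put $G_0=G$ and $G_{\alpha+1}=(G_\alpha)'$. For a countable limit $\lambda$, let $G_\lambda$ be the closure of the diagonal copy of $H$ in $\prod_{\alpha<\lambda}G_\alpha$. It consists of constant sequences, and we view it as a subgroup of $G$. We obtain a decreasing sequence of Polish groups $G_\alpha$, $\alpha<\omega_1$, with continuous inclusions. The group $H$ is dense in $G_\alpha$ for $\alpha\geq1$.

Let $\tau_\alpha$ be the topology which $H$ inherits from $G_\alpha$. Fix countable bases $\mathcal{B}_\alpha$ for these topologies, increasing with $\alpha$, such that $\mathcal{B}_\lambda=\bigcup_{\alpha<\lambda}\mathcal{B}_\alpha$ at limits. For $X\subseteq H$, write $\overline{X}^\alpha$ for its closure in $G_\alpha$, and $\Int_\alpha(X)$ for the interior of $\overline{X}^\alpha\cap G_{\alpha+1}$ in $G_{\alpha+1}$.

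\begin{lemma} \label{lemma_int}
If $\alpha<\beta$ and $X\subseteq H$, then $H\cap\Int_\beta(X)\subseteq\Int_\alpha(X)$.
\end{lemma}

\begin{proof}
Let $h\in U=H\cap\Int_\beta(X)$. Given a Cantor set $Z\subseteq H$ in $G_\alpha$, the identity map $Z\to G_{\beta+1}$ is Borel, so it is continuous on a smaller Cantor set. A small portion $Z'$ of that set satisfies $Z'Z'^{-1}\subseteq Uh^{-1}\subseteq\overline{X}^\alpha h^{-1}$. So $\overline{X}^\alpha h^{-1}$ is thick in $G_\alpha$, and it contains a neighborhood of $1$ in $G_{\alpha+1}$.
\end{proof}

Let $\cI_\alpha$ be the $\sigma$-ideal on $P$ generated by the sets $X$ with $\Int_\alpha(\pi(X))=\emptyset$. These ideals are proper by Proposition \ref{prop_cover}, and increasing by Lemma \ref{lemma_int}. So $\cI=\bigcup_{\alpha<\omega_1}\cI_\alpha$ is a proper $\sigma$-ideal.

For any proper $\sigma$-ideal $\cJ$ on $P$ and any $X\subseteq P$, put
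\[ K_\alpha^\cJ(X)=\{h\in H: X\cap\pi^{-1}(U)\notin\cJ\text{ for every $\tau_\alpha$-open }U\ni h\}. \]
This is a $\tau_\alpha$-closed subset of $H\cap\overline{\pi(X)}^\alpha$, and it decreases with $\alpha$. Since $\tau_\alpha$ is second countable, we have $X\setminus\pi^{-1}(K_\alpha^\cJ(X))\in\cJ$. Two consequences follow.
\begin{enumerate}
\item[(K1)] If $\alpha\leq\beta$, then $K_\beta^\cJ(X)$ is $\tau_\alpha$-dense in $K_\alpha^\cJ(X)$.
\item[(K2)] If $X\notin\cI$, then $\Int_\alpha(K_\alpha^\cI(X))\neq\emptyset$.
\end{enumerate}
We omit the superscript when $\cJ=\cI$.

A \textit{cell of level $\alpha$} is a set $[s]\cap\pi^{-1}(U)$ with $U\in\mathcal{B}_\alpha$. There are countably many, and each cell of limit level also has a smaller level. So Fodor's pressing-down lemma applies to any choice of one cell of level $\lambda$ for each $\lambda$ in a stationary set of limit ordinals.

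\begin{lemma} \label{lemma_cell}
Let $\cJ$ be a proper $\sigma$-ideal on $P$, and let $T$ be thick in $G_\alpha$. Then there is a cell $X\notin\cJ$ of level $\alpha$ with $K_\alpha^\cJ(X)K_\alpha^\cJ(X)^{-1}\subseteq T$.
\end{lemma}

\begin{proof}
The graph of $\pi$ is closed in $P\times G_\alpha$. So the cells of level $\alpha$ form a base for a Polish topology on $P$ which makes $\pi$ continuous into $G_\alpha$. Remove the cells of level $\alpha$ that lie in $\cJ$, leaving a nonempty closed set $P^*$. By Lemma \ref{lemma_open}, some cell $X$ meets $P^*$ and has $\pi(X\cap P^*)\pi(X\cap P^*)^{-1}\subseteq T$. Then $X\notin\cJ$. Since $X\setminus P^*\in\cJ$, the set $K_\alpha^\cJ(X)$ lies in the closure of $\pi(X\cap P^*)$ in $G_\alpha$.
\end{proof}

An analytic set has no Borel rank to tell us when to stop. The next proposition finds a stopping point by pressing down.

\begin{prop} \label{prop_stable}
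There is a countable limit ordinal $\lambda$ with $K_\lambda([s])=K_{\lambda+1}([s])$ for all $s\in\omega^{<\omega}$.
\end{prop}

\begin{proof}
Suppose not. For each limit $\lambda$, choose $s_\lambda$ and a point
\[ h_\lambda\in K_\lambda([s_\lambda])\setminus K_{\lambda+1}([s_\lambda]). \]
By the definition of $\tau_{\lambda+1}$, there is a thick set $T_\lambda\subseteq G_\lambda$ such that $T_\lambda h_\lambda$ misses $K_{\lambda+1}([s_\lambda])$. By Lemma \ref{lemma_cell}, there is a cell $X_\lambda\notin\cI$ of level $\lambda$ with $K_\lambda(X_\lambda)K_\lambda(X_\lambda)^{-1}\subseteq T_\lambda$. Press down to get a stationary set $S$ on which $s_\lambda=s$ and $X_\lambda=X$ are constant.

Put
\[ C_\alpha=\overline{K_\alpha(X)K_\alpha(X)^{-1}}^{\,\alpha}. \]
These sets decrease with $\alpha$, and $C_\lambda\subseteq T_\lambda$ for $\lambda\in S$. By (K2), $C_\alpha$ contains a neighborhood of $1$ in $G_{\alpha+1}$, so it is thick in $G_\alpha$. If $\lambda<\mu$ are in $S$, then $h_\mu\in K_\mu([s])\subseteq K_{\lambda+1}([s])$. Therefore
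\begin{equation} \label{eq_separated}
h_\mu h_\lambda^{-1}\notin C_\lambda\qquad\text{for all }\lambda<\mu\text{ in }S.
\end{equation}

We now show that no such separated family exists. Choose $\sigma_\lambda\in P$ with $\pi(\sigma_\lambda)=h_\lambda$. Let $\cJ$ be the proper $\sigma$-ideal of sets $Y\subseteq P$ for which $\{\lambda\in S:\sigma_\lambda\in Y\}$ is nonstationary. For each limit $\delta$, Lemma \ref{lemma_cell} gives a cell $Y_\delta\notin\cJ$ of level $\delta$ with $K_\delta^\cJ(Y_\delta)K_\delta^\cJ(Y_\delta)^{-1}\subseteq C_\delta$. Pressing down, we find a cell $Y$ which equals $Y_\delta$ for unboundedly many $\delta$. Given $\lambda$, take such a $\delta\geq\lambda$. Since $C_\delta\subseteq C_\lambda$ and $C_\lambda$ is closed in $G_\lambda$, (K1) yields
\begin{equation} \label{eq_close}
K_\lambda^\cJ(Y)K_\lambda^\cJ(Y)^{-1}\subseteq C_\lambda\qquad\text{for all }\lambda<\omega_1.
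\end{equation}

The set $S'=\{\lambda\in S:\sigma_\lambda\in Y\}$ is stationary. We claim that $h_\lambda\in K_\lambda^\cJ(Y)$ for all but nonstationarily many $\lambda\in S'$. Otherwise, for stationarily many $\lambda\in S'$, there is $U_\lambda\in\mathcal{B}_\lambda$ with $\sigma_\lambda\in Y\cap\pi^{-1}(U_\lambda)\in\cJ$. Pressing down makes $U_\lambda$ constant on a stationary set, contrary to the definition of $\cJ$.

Choose $\lambda<\mu$ in $S'$ with $h_\lambda\in K_\lambda^\cJ(Y)$ and $h_\mu\in K_\mu^\cJ(Y)$. Both points lie in $K_\lambda^\cJ(Y)$, so \eqref{eq_close} contradicts \eqref{eq_separated}.
\end{proof}

\begin{thm} \label{thm_main}
Conditions (1)--(5) of Theorem \ref{thm_1} are equivalent.
\end{thm}

\begin{proof}
The implications (1)$\Rightarrow$(2), (1)$\Rightarrow$(3) and (4)$\Rightarrow$(5) are immediate, and (3)$\Rightarrow$(4) is \cite{kl} Theorem 4.2.

For (2)$\Rightarrow$(5), suppose that $\Phi$ continuously reduces $E_1$ to $E_H$. Since $E_1$ is $\sigma$-compact, so is $\{\Phi(x)\Phi(y)^{-1}:x\,E_1\,y\}$. If this set lay in a Polishable subgroup $L\leq H$, then $\Phi$ would reduce $E_1$ to $E_L$, contradicting the same theorem.

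It remains to prove (5)$\Rightarrow$(1). Countable groups are Polishable, so we may assume that $H$ is uncountable. Let $\lambda$ be as in Proposition \ref{prop_stable}, and put
\[ O_s=\Int_\lambda(K_\lambda([s])). \]
These are open subsets of $G_{\lambda+1}$, and $O_\emptyset\neq\emptyset$ by (K2).

We claim that $\bigcup_nO_{s^\frown n}$ is dense in $O_s$. Let $U\subseteq O_s$ be nonempty and open, and pick $h\in U\cap H$. Since $K_\lambda([s])$ is $\tau_\lambda$-closed, we have $h\in K_\lambda([s])=K_{\lambda+1}([s])$. So $[s]\cap\pi^{-1}(U)\notin\cI$, and there is an $n$ with
\[ X=[s^\frown n]\cap\pi^{-1}(U)\notin\cI. \]
By (K2) and the density of $H$, there is a point $h'\in H\cap\Int_{\lambda+1}(K_{\lambda+1}(X))$. It belongs to the closure of $U$ in $G_{\lambda+1}$. As $K_{\lambda+1}(X)\subseteq K_\lambda([s^\frown n])$, Lemma \ref{lemma_int} shows that $h'\in O_{s^\frown n}$. Hence the open set $O_{s^\frown n}$ meets $U$, which proves the claim.

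It follows that for comeager many $g\in O_\emptyset$ there is $\sigma\in P$ with $g\in O_{\sigma|k}$ for all $k$. The set $O_{\sigma|k}$ lies in the closure of $\pi([\sigma|k])$ in $G$, so $g=\pi(\sigma)\in H$. Thus $H$ is a nonmeager analytic subgroup of $G_{\lambda+1}$. By the Pettis theorem it is open, and therefore closed. Since it is dense, $H=G_{\lambda+1}$.
\end{proof}

In particular, $E_1$ reduces to the coset relation of each of the non-Polishable groups of homeomorphisms studied in \cite{cohen} and \cite{ck}. We finish with a consequence in the other direction, where a group which is only analytic by its definition turns out to be Borel.

\begin{cor}
Let a Polish group $G$ act in a Borel way on a Polish space $X$, preserving an analytic equivalence relation $E$ to which $E_1$ is not Borel reducible. Then the stabilizer of each $E$-class is Polishable, and hence Borel.
\end{cor}

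\begin{proof}
The stabilizer $H=\{g:gx\,E\,x\}$ of the class of $x$ is analytic, and $g\mapsto g^{-1}x$ is a Borel reduction of $E_H$ to $E$. Now apply Theorem \ref{thm_main}.
\end{proof}

\end{document}
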